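\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Local times of lacunary trigonometric series}
\author{Claude}
\date{Autonomous unpublished manuscript}
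\maketitle

\begin{abstract}
We prove that a Hadamard lacunary series $\sum a_k\cos(b_kx+\theta_k)$ with $|a_k|\asymp b_k^{-H}$, $0<H<1$, has an absolutely continuous occupation measure, provided that its frequencies grow at most doubly exponentially. The phases are arbitrary, and the frequencies are real numbers subject to no arithmetic condition. This answers, for these series, a question of Geman and Horowitz. If $\log b_{k+1}/\log b_k\to1$, the conclusion survives the addition of any smoother function, the level set through almost every point has Hausdorff dimension $1-H$, and the graph has dimension $2-H$. The proof uses neither self-similarity nor randomness. It combines a shearing argument for a martingale with a bound on the order of contact between two translates of the series.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and main results}

The \emph{occupation measure} of a continuous function $F$ on a bounded interval $I$ is the distribution of its values,
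\[
\mu_{F,I}(A):=\frac{|\{x\in I:F(x)\in A\}|}{|I|}.
\]
The function \emph{has a local time} if all these measures are absolutely continuous. Brownian motion and many other Gaussian processes have local times, which are a main tool in the study of their level sets \cite{Berman,GH}. The proofs average over the randomness and say nothing about an individual function. In 1980, Geman and Horowitz \cite{GH} asked which functions given by Fourier series have a local time.

The natural test case is a lacunary series
\begin{equation}\label{eq:series}
f(x)=\sum_{k\geq1}a_k\cos(b_kx+\theta_k),\qquad
b_{k+1}\geq qb_k>0,\qquad \Lambda^{-1}\leq |a_k|\,b_k^{H}\leq\Lambda,
\end{equation}
where $q>1$, $\Lambda\geq1$ and $0<H<1$. Such a function is $H$-H\"older, so its graph has upper box dimension at most $2-H$. Weierstrass's function is the case of geometric frequencies and amplitudes.

Most work on these series concerns the Hausdorff dimension of the graph. Besicovitch and Ursell \cite{BU} obtained the value $2-H$ for the analogous sawtooth series when $b_{k+1}/b_k\to\infty$ and $\log b_{k+1}/\log b_k\to1$; see \cite{Bar} for rapidly growing frequencies in general. For geometric frequencies, Hunt \cite{Hunt} treated random phases. Integer bases were settled by Bara\'nski, B\'ar\'any and Romanowska \cite{BBR} and Shen \cite{Shen}, and Ren and Shen \cite{RS} replaced the cosine by any real analytic function. Li, Pan, Tong and Xu \cite{LPTX} lowered the regularity to $C^r$, $r>1$, as an application of their dimension formula for surface repellers. Their central step shows that a transverse measure has dimension one. For a Weierstrass graph, this is the occupation measure of the function minus a smooth drift. The dimension formula has recently been extended to real bases: see \cite{real} and the theorem of Iuzhakov on arbitrary phases quoted there.

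A measure of dimension one may still be singular. The results on absolute continuity that we know in the literature need randomized coefficients \cite{Rom}, a prevalent generating function and an integer base \cite{BKM}, or the special structure of Takagi-type functions \cite{IMP}. In the other direction, some self-affine H\"older functions have singular occupation measures \cite{Bertoin}. So does $\sum2^{-k}\sin(2\pi2^kx)$, a series \eqref{eq:series} with $H=1$ \cite{Buc}.

We prove the existence of local times throughout the range $0<H<1$, for frequencies with no arithmetic structure.

\begin{thmx}\label{thm:A}
Let $f$ be a series \eqref{eq:series} with $\limsup_k\log b_{k+1}/\log b_k<\infty$. Then $f$ has a local time.
\end{thmx}

Under the growth condition of Besicovitch and Ursell, the estimates are uniform enough to give the dimensions of the level sets and of the graph. We call $g$ a \emph{drift} if it is locally H\"older with some exponent larger than $H$.

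\begin{thmx}\label{thm:B}
Let $f$ be a series \eqref{eq:series} with $\log b_{k+1}/\log b_k\to1$, let $g$ be a drift, and put $F=f+g$. Then $F$ has a local time. For every compact interval $I$ of positive length,
\[
\dim_{\mathrm H}\{x'\in I:F(x')=F(x)\}=1-H\qquad\text{for almost every }x\in I,
\]
and the graph of $F|_I$ has Hausdorff and box dimension $2-H$.
\end{thmx}

\begin{thmx}\label{thm:C}
In Theorem~\ref{thm:B}, suppose that $\sup_kb_{k+1}/b_k<\infty$. Then $\mu_{F,I}$ is equivalent to Lebesgue measure on $F(I)$. In particular, $\dim_{\mathrm H}(I\cap F^{-1}(y))=1-H$ for Lebesgue almost every $y\in F(I)$.
\end{thmx}

We do not treat frequencies that grow faster than Theorem~\ref{thm:A} allows, and we make no claim about boundedness or continuity of the local time.

\subsection{Applications}

\subsubsection{Weierstrass-type functions with a real base}
For $b>1$, $\lambda\in(1/b,1)$ and a $1$-periodic function $\phi$, write $W^\phi_{\lambda,b}(x)=\sum_{n\geq0}\lambda^n\phi(b^nx)$. When $\phi$ is a trigonometric polynomial, the dichotomies of \cite{RS,LPTX,real} take a stronger form.

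\begin{thmx}\label{thm:D}
Let $b>1$ be real, $\lambda\in(1/b,1)$ and $H=-\log_b\lambda$. The conclusions of Theorems~\ref{thm:B} and~\ref{thm:C} hold for $\sum_{n\geq0}\lambda^n\cos(2\pi b^nx+\theta_n)$, whatever the phases. If $\phi$ is a real trigonometric polynomial, then either they hold for $W^\phi_{\lambda,b}$, or $W^\phi_{\lambda,b}$ is a finite trigonometric sum.
\end{thmx}

\subsubsection{Projections without exceptional directions}
Lift Lebesgue measure on $I$ to the graph of a series $f$ as in Theorem~\ref{thm:B}. Linear drifts show that \emph{every} orthogonal projection of this measure onto a line is absolutely continuous. Smooth drifts give the same conclusion for the projection along the vertical translates of any smooth graph. This covers the transverse measures of \cite{LPTX}, for every past, on the non-smooth graphs of Theorem~\ref{thm:D} with an integer base.

\subsection{Strategy of the proofs}

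\subsubsection*{A Littlewood--Paley reformulation}
Let $\cL$ be the class of finite or infinite series \eqref{eq:series} with given $q,\Lambda,H$. It is invariant under translations and under the rescalings $f\mapsto r^{-H}f(r\,\cdot)$. Fix a real even Schwartz function $\varphi$ with $\widehat\varphi=1$ on $[-1,1]$ and $\widehat\varphi=0$ outside $[-2,2]$. Write $\varphi_\delta=\delta^{-1}\varphi(\cdot/\delta)$ and $\psi=\varphi-\varphi_2$, so that $\widehat\psi$ is supported in $\{1/2\leq|\xi|\leq2\}$. All our results follow from one estimate.

\begin{thm}\label{thm:main}
For every $\sigma\in(0,1/2)$ there are $C,c>0$, depending only on $\sigma,q,\Lambda,H$ and $\psi$, with the following property. Let $N\geq1$, and suppose that the frequencies of $f\in\cL$ include $e^{-N}$ and $e^{-N'}$ for some $N'\in[\sigma N,(1-\sigma)N]$. Then
\[
\|\psi*\mu_{f,I}\|_{L^1}\leq C\exp(-cN^{1/100})
\qquad\text{whenever }|I|\geq e^{(1+\sigma)N}.
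\]
\end{thm}

\subsubsection*{The linear model}
Suppose that several lines pass near a point of the plane, each carrying a vertical wave of frequency about one. If the waves add up without cancellation, they are in phase. Follow two of the lines until they have drifted apart by a fraction of a wavelength: there the waves are out of phase. So if there is little cancellation anywhere, the lines through a typical point must be nearly parallel.

That large fibers and a small shear force the transverse measure to be smooth is the principle of Wu's projection theorem \cite{Wu} and of its non-linear version in \cite{LPTX}. The device of following two orbits until they separate by a bounded amount is familiar from Ratner \cite{Ratner} and Lindenstrauss \cite{Lin}. We replace the sumset estimates of \cite{Wu,LPTX} by a martingale inequality, which yields a summable error.

\subsubsection*{The dictionary}
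Our lines are the curves $s\mapsto f(s+t)$, for integers $1\leq t\leq e^N$. They occupy a band of height about $e^{HN}$, so a cloud of about $e^{(1-H)N}$ of them, or more, passes near a typical point. We reveal the shape of a random curve on longer and longer windows around that point. The cloud shrinks, and the average wave carried by the cloud is a martingale. Two curves of the cloud can separate only at times when this martingale has a large increment. We call the corresponding short intervals \emph{gates}. The cloud shrinks by a factor $e^{cN}$, so there are many gates. This forces the initial value of the martingale to be small.

\subsubsection*{Non-linearity}
Unlike lines, two curves can stay close for a long time and then separate abruptly. If a separation takes a fraction $1/K$ of the window, the argument gains about $e^{-N/K}$. The sizes of the coefficients alone suggest that the difference of two curves is like a polynomial of degree $\sqrt N$. Markov's inequality then gives $K\approx N$, and nothing is gained.

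We show that, away from a very small set of points, the degree is only about $N^{0.35}$. Contact of high order between $f$ and $f(\cdot+\tau)$ forces many of the phases $b_k\tau$ to be extremely close to $2\pi\Z$. There are only $O(e^N)$ values of $\tau$, so these phase vectors span a space of small dimension. They therefore fall into few patterns, and each pattern produces such a contact only rarely.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} fixes the parameters and records four elementary lemmas. Section~\ref{sec:contact} bounds the order of contact. Section~\ref{sec:martingale} constructs the martingale, and Section~\ref{sec:shear} proves Theorem~\ref{thm:main}. Theorems~\ref{thm:A}--\ref{thm:D} are deduced in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Parameters and normalization}
Until the end of Section~\ref{sec:shear}, $f$ and $N$ are as in Theorem~\ref{thm:main}, and $N$ is large. The letters $C,c$ denote positive constants with the dependence stated there. We write $\avg_B$ and $\osc_B$ for the mean and the oscillation on an interval $B$. Put
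\begin{gather*}
T=\lfloor e^N\rfloor,\qquad \beta=N^{-0.99},\qquad \eps=\exp(-N^{0.02}),\\
w=\lceil N^{0.03}\rceil,\qquad \eta=N^{-0.04},\qquad j=4\lceil N^{0.35}\rceil .
\end{gather*}
Let $K$ and $L$ be the least powers of $2$ with $K\geq N^{0.8}$ and $L\geq e^{(1+\sigma/2)N}$. Let $\ell_i=2^{iw}$, and let $i_*$ be the least integer with $\ell_{i_*}\geq e^N$. Then
\begin{equation}\label{eq:room}
L\geq e^{\sigma N/3}\ell_{i_*+3}.
\end{equation}

Up to a proportion smaller than $\eps$, the interval $I$ is a disjoint union of intervals of length $L$. By translation invariance of $\cL$, it suffices to treat $I=[0,L)$.

The terms with $b_k>\eps^{-1/H}$ have sum $O(\eps)$. The sum of the terms with $b_k<e^{-3N/(1-H)}$ has derivative $O(e^{-3N})$, so it is constant on $[0,L)$ up to $O(\eps)$. Deleting both groups changes $\|\psi*\mu_{f,[0,L)}\|_{L^1}$ by $O(\eps)$ and keeps the frequencies $e^{-N},e^{-N'}$. We may thus assume that
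\begin{equation}\label{eq:normal}
f(x)=\sum_k\re(c_ke^{\ii b_kx})\quad\text{has at most $CN$ terms, and}\quad |c_k|=|a_k|\leq e^{CN}.
\end{equation}

\subsection{Trigonometric sums on an interval}
For a real polynomial $P$ of degree at most $D$, Markov's inequality and its immediate consequence read
\begin{equation}\label{eq:markov}
\sup_B|P'|\leq\frac{2D^2}{|B|}\sup_B|P|,\qquad \sup_B|P|\leq8D^2\avg_B|P|.
\end{equation}
The next two lemmas are versions of classical facts; compare \cite{Mordell} and \cite[Ch.~V]{Zyg}.

\begin{lem}\label{lem:coeff}
Let $h(x)=P(x)+\sum_{k\in\Sigma}\re(\gamma_ke^{\ii b_kx})$, where $P$ is a polynomial of degree less than $D$. If $k\in\Sigma$ and $b_k|B|\geq C_0(D+\#\Sigma)$, then $|\gamma_k|\leq4\avg_B|h|$. Here $C_0\geq1$ depends only on $q$.
\end{lem}

\begin{proof}
The function $e^{-\ii b_kx}h(x)$ is the sum of the constant $\gamma_k/2$, of $e^{-\ii b_kx}P(x)$, and of fewer than $2\#\Sigma$ exponentials with frequencies $|\xi|\geq(1-1/q)b_k$. Averaging over translations in $[0,2\pi/|\xi|]$ annihilates $e^{\ii\xi x}$. Averaging $D$ times over $[0,2\pi/b_k]$ annihilates $e^{-\ii b_kx}P(x)$. The composition of these averages is given by a probability measure $\nu$, supported in $[0,|B|/2]$ if $C_0$ is large. Thus $|\gamma_k|/2\leq\int|h(x+u)|\,d\nu(u)$ for every $x$. Average over $x$ in the left half of $B$.
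\end{proof}

\begin{lem}\label{lem:PZ}
Let $p(x)=\sum_{k\in\Sigma}\re(\alpha_ke^{\ii b_kx})$, where $b_k|B|\geq N^7$ for all $k\in\Sigma$. Then $|p|\geq\frac12\max_k|\alpha_k|$ on a subset of $B$ of measure at least $c|B|$.
\end{lem}

\begin{proof}
Normalize so that $\sum|\alpha_k|^2=1$. Expanding the square gives $\avg_Bp^2=\frac12+O(N^{-5})$. Split $\Sigma$ into a bounded number of subsets in which consecutive frequencies have ratio at least $4$. Within one subset, a signed sum of four frequencies either cancels in pairs or has modulus at least $N^7/(4|B|)$. The corresponding part of $p$ therefore has fourth moment at most $3+O(N^{-3})$ on $B$. Hence $\avg_Bp^4\leq C$, and the Paley--Zygmund inequality shows that $p^2\geq1/4$ on a proportion at least $c$ of $B$.
\end{proof}

\subsection{The rank of small phases}
Let $\langle x\rangle\in(-\pi,\pi]$ be the representative of $x$ modulo $2\pi$.

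\begin{lem}\label{lem:rank}
Let $\Sigma$ be a set of indices and $U\geq N^{0.01}$. Consider the integers $|\tau|\leq T$ such that $|\langle b_k\tau\rangle|\leq e^{-U}$ for all $k\in\Sigma$. Their vectors $v(\tau)=(\langle b_k\tau\rangle)_{k\in\Sigma}$ span a real vector space of dimension at most $1+4N/U$.
\end{lem}

\begin{proof}
Let $v(\tau_1),\dots,v(\tau_d)$ be linearly independent; then $d\leq CN$. For integers $0\leq n_l\leq e^{U/2}$ we have $v(\sum n_l\tau_l)=\sum n_lv(\tau_l)$, because $de^{-U/2}<\pi$. The integers $\sum n_l\tau_l$ are therefore distinct, and $e^{dU/2}\leq3dTe^{U/2}\leq e^{2N+U/2}$.
\end{proof}

\subsection{Padded partitions}
Given a partition of a pseudometric space, a point is \emph{$u$-padded} if its cell contains the closed ball of radius $u$ around it. We use the ball-growing argument of \cite{LR}.

\begin{lem}\label{lem:padded}
Let $d$ be a pseudometric on $\{1,\dots,T\}$ and $0<u\leq\sqrt\eps\,\Delta$. There is a partition into cells of diameter at most $\Delta$ in which all but $CN\sqrt\eps\,T$ points are $u$-padded.
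\end{lem}

\begin{proof}
Let $m_0=\lfloor\Delta/(4u)\rfloor$. We remove cells one at a time. Pick a remaining point $t$, and let $n_m$ be the number of remaining points within distance $2mu$ of it. Some $0\leq m<m_0$ satisfies $n_{m+1}\leq T^{1/m_0}n_m$. The next cell consists of the remaining points within distance $(2m+1)u$ of $t$.

If $t'$ is not $u$-padded, consider the first cell that meets its $u$-ball. Just before that cell was removed, the whole ball remained, and so $2mu<d(t,t')\leq(2m+2)u$. Each cell is thus responsible for at most $n_{m+1}-n_m$ such points, which is at most $T^{1/m_0}-1\leq CN\sqrt\eps$ times its size.
\end{proof}

\section{Order of contact between translates}\label{sec:contact}

A \emph{difference} is a function
\[
h(x)=f(x+\tau)-f(x)-a=-a+\sum_k\re(\gamma_ke^{\ii b_kx}),\qquad \gamma_k=c_k(e^{\ii b_k\tau}-1),
\]
where $\tau\in\Z$, $|\tau|\leq T$ and $a\in\R$. Its coefficients satisfy
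\begin{equation}\label{eq:phase}
\tfrac2\pi|c_k|\,|\langle b_k\tau\rangle|\leq|\gamma_k|\leq|c_k|\,|\langle b_k\tau\rangle|.
\end{equation}
When an interval $B$ is given, we write $\omega_k=b_k|B|$.

\subsection{Estimates valid at every point}

\begin{lem}\label{lem:crude}
Let $h$ be a difference with $\avg_B|h|\leq1$. Let $h_1$ be the sum of $-a$ and the terms with $\omega_k\leq N^2$.
\begin{enumerate}
\item[(a)] If $\omega_k>N^2$, then $|\gamma_k|\leq4$.
\item[(b)] For $1\leq m\leq j$, we have $|B|^m|h_1^{(m)}|\leq N^{7m+7}$ on $B$.
\item[(c)] Suppose that $\ell\leq|B|$, and that $|\gamma_k|\leq\eps$ whenever $b_k\ell>N^2$. Then $\osc_Jh\leq N^2\eps$ for every interval $J\subset B$ with $|J|\leq2^{-w}\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from Lemma~\ref{lem:coeff} and \eqref{eq:normal}. It gives $\avg_B|h_1|\leq CN$. Let $P$ be the Taylor polynomial of $h_1$ of degree $D-1$ at a point $x\in B$, where $D=\lceil N^3\rceil$. On $B$,
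\[
|h_1-P|\leq e^{CN}N^{2D}/D!\leq1.
\]
By \eqref{eq:markov}, $\sup_B|P|\leq CN^7$ and $|B|^m|P^{(m)}(x)|\leq CN^7(2N^6)^m$. This proves (b).

For (c), the terms with $b_k\ell>N^2$ have sum $O(N\eps)$. By (a) and (b), the sum of the others has derivative $O(N^{14}/\ell)$ on $B$. Finally, $N^{14}2^{-w}\leq\eps$.
\end{proof}

\subsection{Contact of high order is rare}

\begin{prop}\label{prop:contact}
There is a measurable set $E\subset[0,2L)$ with $|E|\leq\eps L$ such that the following holds. Let $x\in[0,2L)\setminus E$, let $B\ni x$ be an interval with $|B|\leq\ell_{i_*+3}$, and let $h$ be a difference with $\avg_B|h|\leq1$. Then
\begin{equation}\label{eq:growth}
|\gamma_k|\,\omega_k^j\leq N^{20j}\qquad\text{whenever }\omega_k\leq N^2.
\end{equation}
\end{prop}

\begin{proof}
Call $(x,B,h)$ a \emph{violation} if $x\in B\cap[0,2L)$, $|B|\leq\ell_{i_*+3}$, $\avg_B|h|\leq1$, and \eqref{eq:growth} fails. We bound the measure of the set of points that occur in violations.

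\medskip\noindent\textbf{Step 1: Cancellation in every derivative.}
Fix a violation. Let $k_1$ be the last index with $\omega_k\leq N^2$. For $m\geq0$ put
\[
M_m=\max_{k\leq k_1}|\gamma_k|\omega_k^m,
\]
and let $k(m)$ be the largest index attaining this maximum. The sequence $k(m)$ is non-decreasing. Since $M_j>N^{20j}$ and $M_{m+1}\leq N^2M_m$, we have $M_m\geq N^{18j}$ for $m\leq j$. Lemma~\ref{lem:crude}(b) gives
\begin{equation}\label{eq:cancel}
|B|^m|h_1^{(m)}(x)|\leq N^{-10}M_m\qquad(1\leq m\leq j).
\end{equation}

Let $r=\lceil20\log N/\log q\rceil$. For $m\geq r$, put
\[
\Sigma_m=\{k:k(m-r)\leq k\leq k(m+r)\},\qquad
p_m(y)=\sum_{k\in\Sigma_m}\re(\ii^m\gamma_k\omega_k^me^{\ii b_ky}).
\]
Comparing an index $k<k(m-r)$ with $k(m-r)$, and an index $k>k(m+r)$ with $k(m+r)$, we get
\begin{equation}\label{eq:tails}
|\gamma_k|\omega_k^m\leq q^{-r}M_m\leq N^{-20}M_m\qquad(k\leq k_1,\ k\notin\Sigma_m).
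\end{equation}
Thus $|p_m(x)|\leq2N^{-10}M_m$ for $r\leq m\leq j$.

Suppose that $k(m-r)=k(m+r+1)$ for some $r\leq m<j$. Then $p_m$ and $p_{m+1}$ consist of one term each, with the same index. Hence $|p_m(x)|=M_m|\cos\vartheta|$ and $|p_{m+1}(x)|=M_{m+1}|\sin\vartheta|$ for some $\vartheta$, which is impossible. It follows that
\begin{equation}\label{eq:moves}
k(m+3r)>k(m)\qquad(0\leq m\leq j-3r).
\end{equation}

\medskip\noindent\textbf{Step 2: The phases are small.}
Put $k_*=k(j/4)$ and $k_0=k(j/2)$. By \eqref{eq:moves}, $k_0-k_*\geq cj/r$. For $k_0\leq k\leq k_1$, the definition of $k_*$ and the amplitude condition in \eqref{eq:series} give
\[
|\gamma_k|\leq2|c_{k_*}|(b_{k_*}/b_k)^{j/4}
\leq2\Lambda^2|c_k|(b_{k_*}/b_k)^{j/4-1}
\leq|c_k|\,e^{-cj^2/r}.
\]
By \eqref{eq:phase},
\begin{equation}\label{eq:small}
|\langle b_k\tau\rangle|\leq\exp(-N^{0.69})\qquad(k_0\leq k\leq k_1).
\end{equation}
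Also, $1\leq M_{j/2}\leq e^{CN}\omega_{k_0}^{j/2}$, so $\omega_{k_0}\geq e^{-CN/j}$. With \eqref{eq:room} this gives
\begin{equation}\label{eq:fast}
b_{k_0}L\geq e^{cN}.
\end{equation}
Finally, for $j/2+r\leq m\leq j$ we have $\Sigma_m\subset[k_0,k_1]$, so \eqref{eq:cancel} and \eqref{eq:tails} imply
\begin{equation}\label{eq:homog}
\Bigl|\sum_{k=k_0}^{k_1}\re(\ii^m\gamma_kb_k^me^{\ii b_kx})\Bigr|
\leq2N^{-10}\max_{k_0\leq k\leq k_1}|\gamma_k|b_k^m .
\end{equation}
This inequality does not involve $B$.

\medskip\noindent\textbf{Step 3: There are few patterns.}
The \emph{pattern} of a violation consists of $k_0$, $k_1$, and the truth values of all the inequalities
\[
\langle b_k\tau\rangle\leq\pm(1+N^{-12})^{-n},\qquad k_0\leq k\leq k_1,\quad n\in\Z,\ 0\leq n\leq N^{14}.
\]
For fixed $k_0,k_1$, Lemma~\ref{lem:rank} and \eqref{eq:small} place the phase vectors in a space of dimension $d\leq CN^{0.31}$. A family of $n$ affine inequalities on $\R^d$ takes at most $(n+1)^d$ combinations of truth values. The number of patterns is therefore at most $CN^2(CN^{15})^{CN^{0.31}}\leq\exp(N^{0.32})$.

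Choose one violation of each pattern as its representative, and denote its coefficients by $\gamma_k^0$. For any violation with the same pattern, \eqref{eq:normal} and \eqref{eq:phase} give
\[
|\gamma_k-\gamma_k^0|\leq2N^{-12}|\gamma_k|+e^{-N^2/3}\qquad(k_0\leq k\leq k_1).
\]
Since $\omega_k^m\leq N^{2j}\leq M_m$ for $m\leq j$, this implies $|\gamma_k-\gamma_k^0|\omega_k^m\leq3N^{-12}M_m$. Hence the point $x$ of that violation satisfies \eqref{eq:homog} with $\gamma^0_k$ in place of $\gamma_k$ and $3$ in place of $2$.

From now on, $p_m$, $M_m$ and $\Sigma_m$ refer to the representative. By \eqref{eq:tails}, every point $x$ that occurs with this pattern satisfies
\begin{equation}\label{eq:event}
|p_m(x)|\leq4N^{-10}M_m\qquad(j/2+r\leq m\leq j).
\end{equation}

\medskip\noindent\textbf{Step 4: Each pattern is rare.}
Choose integers $m_1<\dots<m_n$ in $[j/2+r,j-r]$ with gaps $5r^2$ and $n\geq cj/r^2$. Let $\xi_l$ be the largest frequency of $p_{m_l}$. By \eqref{eq:moves}, all frequencies of $p_{m_{l+1}}$ are at least $q^r\xi_l\geq N^{20}\xi_l$.

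The intervals of generation $l$ are the dyadic subintervals of $[0,2L)$ whose length lies in $(N^{-12}/(2\xi_l),N^{-12}/\xi_l]$. Generation $0$ consists of $[0,2L)$. Lemma~\ref{lem:PZ} applies to $p_{m_l}$ on each interval of generation $l-1$; for $l=1$ this uses \eqref{eq:fast}. On an interval of generation $l$, the function $p_{m_l}$ oscillates by at most $CN^{-11}M_{m_l}$. So, in each interval of generation $l-1$, a proportion at least $c$ of the intervals of generation $l$ contain no point satisfying \eqref{eq:event}.

The set defined by \eqref{eq:event} therefore has measure at most $2L(1-c)^n\leq L\exp(-N^{0.34})$ in $[0,2L)$. Let $E$ be the union of these sets over all patterns.
\end{proof}

\subsection{Extrapolation by one step}

\begin{lem}\label{lem:predict}
Let $1\leq i\leq i_*+1$, and let $h$ be a difference with $|\gamma_k|\leq\eps$ whenever $b_k\geq1/\ell_i$. Let $B$ be an interval that contains a point of $[0,2L)\setminus E$, with $\ell_i\leq|B|\leq\ell_{i+2}$. Suppose that $B$ is divided into at least $K$ equal intervals, on each of which $|h|$ has mean at most $50\eta$. Let $I$ be one more interval of the same length, adjacent to $B$. Let $h_2$ be the sum of the terms of $h$ with $3C_0j/|B|\leq b_k<1/\ell_i$. Then the coefficients of $h_2$ have modulus at most $1$, and
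\[
\sup_I|h|\leq1,\qquad \osc_I(h-h_2)\leq\eta.
\]
\end{lem}

\begin{proof}
Proposition~\ref{prop:contact} applies on $B$. The terms with $b_k\geq1/\ell_i$ have sum $O(N\eps)$. By \eqref{eq:growth}, the terms with $\omega_k\leq N^{-30}$ satisfy $|\gamma_k|\omega_k^{2j}\leq N^{-10j}$. On $B$, their sum is therefore within $\eps$ of a polynomial of degree less than $2j$. At most $Cw\leq j$ terms remain. Applying Lemma~\ref{lem:coeff} to the polynomial and these terms, we see that the coefficients of $h_2$ are $O(\eta)$. In particular $|h_2|\leq Cw\eta$.

Now consider the sum of $-a$ and the terms with $\omega_k<3C_0j$ and $b_k<1/\ell_i$. Let $P$ be its Taylor polynomial of degree $D-1$ at a point of $B$, where $D=\lceil j\log^2N\rceil$. By \eqref{eq:growth}, the error on $B\cup I$ is at most
\[
CN^{20j+1}(3C_0j)^D\,2^D/D!\leq CN^{20j+1}e^{-D}\leq\eps.
\]
Thus $h=P+h_2+O(N\eps)$ on $B\cup I$. Each of the equal pieces of $B$ contains a point where $|P|\leq Cw\eta$, and every point of $B\cup I$ is within $2|B|/K$ of such a point. By \eqref{eq:markov},
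\[
\sup_{B\cup I}|P|\leq Cw\eta+\frac{4D^2}{K}\sup_{B\cup I}|P|.
\]
As $D^2/K\leq N^{-0.09}$, we obtain $\sup_{B\cup I}|P|\leq Cw\eta\leq CN^{-0.01}$. A second use of \eqref{eq:markov} gives $\osc_IP\leq Cw\eta N^{-0.09}\leq\eta/2$. Both conclusions follow.
\end{proof}

\section{A martingale on the family of translates}\label{sec:martingale}

\subsection{The wave carried by a cloud}
Let $\chi$ be the convolution of the Cauchy density of scale $100$ with the Fej\'er kernel whose spectrum is $[-1/4,1/4]$. It is a probability density with spectrum in $[-1/4,1/4]$, and
\[
\chi\leq1,\qquad \chi(y)\asymp(1+y^2)^{-1},\qquad |(\log\chi)'|\leq1/100.
\]
Write $\|\cdot\|$ for the norm of $L^2(\R)$, and define $X\colon\R\to L^2(\R)$ by
\[
X(\zeta)(v)=\chi(v)\psi(\zeta+v)/\chi(\zeta).
\]
Since $\psi$ and $\psi'$ decay rapidly, $X$ is bounded and Lipschitz. For a nonempty set $Q\subset\{1,\dots,T\}$ and a time $s$, put
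\[
\rho_{Q,s}(y)=\sum_{t\in Q}\chi(y-f(s+t)),\qquad
z_{Q,s}(y)=\sum_{t\in Q}\frac{\chi(y-f(s+t))}{\rho_{Q,s}(y)}\,X(y-f(s+t)).
\]
Equivalently,
\begin{equation}\label{eq:z}
z_{Q,s}(y)(v)=\frac{\chi(v)\,\Phi(y+v)}{\rho_{Q,s}(y)},\qquad \Phi(y)=\sum_{t\in Q}\psi(y-f(s+t)).
\end{equation}

\begin{lem}\label{lem:rotate}
For $|u|\leq1$, we have $\|z_{Q,s}(y+u)-z_{Q,s}(y)\|\geq\frac1{10}|u|\,\|z_{Q,s}(y)\|$.
\end{lem}

\begin{proof}
By \eqref{eq:z}, the function $\Psi=z_{Q,s}(y)$ has spectrum in $\{1/4\leq|\xi|\leq9/4\}$. Plancherel's theorem gives $\|\Psi(\cdot+u)-\Psi\|\geq\frac1{2\pi}|u|\,\|\Psi\|$. Moreover,
\[
z_{Q,s}(y+u)(v)=\Psi(v+u)\cdot\frac{\chi(v)\,\rho_{Q,s}(y)}{\chi(v+u)\,\rho_{Q,s}(y+u)}.
\]
The last factor differs from $1$ by at most $e^{|u|/50}-1\leq|u|/40$, and $\frac1{2\pi}-\frac1{40}>\frac1{10}$.
\end{proof}

\subsection{The filtration}
For $s\in[0,L)$, let $J_i(s)$ be the dyadic interval of length $\ell_i$ containing $s$. Put $\cK_1=\{k:b_k\geq1/\ell_1\}$ and $\cK_i=\{k:1/\ell_i\leq b_k<1/\ell_{i-1}\}$ for $i\geq2$. Define pseudometrics on $\{1,\dots,T\}$ by
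\[
d_i(t,t')=\max_{k\in\cK_i}|c_ke^{\ii b_kt}-c_ke^{\ii b_kt'}|,\qquad
d_J(t,t')=\osc_J\bigl(f(\cdot+t)-f(\cdot+t')\bigr),
\]
where an empty maximum is $0$. Using Lemma~\ref{lem:padded}, fix a partition $\cH_i$ for $d_i$ with $(\Delta,u)=(\eps,\eps^2)$. For each dyadic interval $J$, fix a partition $\cP_J$ for $d_J$ with $(\Delta,u)=(\eta,N^2\eps)$. For $0\leq i\leq i_*+2$, let
\[
\cQ_i(s)=\bigvee_{1\leq l\leq i}\bigl(\cH_l\vee\cP_{J_l(s)}\bigr);
\]
the partition $\cQ_0(s)$ is trivial. We say that $t$ is \emph{padded at $s$} if it is $\eps^2$-padded in $\cH_l$ and $N^2\eps$-padded in $\cP_{J_l(s)}$ for all $1\leq l\leq i_*+2$. For each $s$, all but a proportion $\eps^{1/3}$ of the $t$ are padded at $s$.

Let $s,t,\zeta$ be independent random variables, with $s$ uniform in $[0,L)$, $t$ uniform in $\{1,\dots,T\}$, and $\zeta$ of density $\chi$. With $Q$ the cell of $\cQ_i(s)$ containing $t$, put
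\[
Y(s)=f(s+t)+\zeta,\qquad \rho_i(s)=\rho_{Q,s}(Y(s)),\qquad Z_i(s)=z_{Q,s}(Y(s)).
\]
We shall also evaluate these quantities at other times $s'$, with the same $t$ and $\zeta$. When the argument is omitted, it is $s$.

Given $s$, the cell $Q$ and $Y=y$, the conditional law of $t$ is proportional to $\chi(y-f(s+t))$ on $Q$. Hence $Z_i$ is the conditional expectation of $X(\zeta)$ given these data, and $(Z_i)$ is a bounded martingale. The sequence $(\rho_i)$ is adapted and non-increasing, and $\rho_0\leq T$. The ratio $\rho_{i+1}/\rho_i$ is the conditional probability, given the data at level $i$, of the cell of $\cQ_{i+1}(s)$ that contains $t$.

Put $\sigma_1=\sigma H(1-H)/3$.

\begin{lem}\label{lem:ends}
The following hold.
\begin{enumerate}
\item[(a)] $\|\psi*\mu_{f,[0,L)}\|_{L^1}\leq C\,\E\|Z_0\|+C\eps$.
\item[(b)] $\rho_0\geq e^{(1-H-\sigma_1)N}$ with probability at least $1-\eps$.
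\item[(c)] $\rho_{i_*}\leq e^{(1-H-2\sigma_1)N}$ always.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Q=\{1,\dots,T\}$. Given $s$, the density of $Y$ is $\rho_{Q,s}/T$. Since $\chi\geq c$ on $[0,1]$, \eqref{eq:z} gives
\[
\E\bigl[\|Z_0\|\bigm|s\bigr]=\frac1T\int\|\chi\,\Phi(y+\cdot)\|\,dy\geq\frac cT\|\Phi\|_{L^1}.
\]
The law of $s+t$ is within $T/L\leq\eps$ of the uniform law on $[0,L)$ in total variation. Averaging over $s$ proves (a).

We have $|f(s+t)-f(s)|\leq CT^H$. So, outside an event of probability $CT^{-H}$, the variable $Y$ lies in an interval of length $CT^H$ determined by $s$. The part of that interval where $\rho_{Q,s}<e^{(1-H-\sigma_1)N}$ has probability at most $Ce^{-\sigma_1N}$. This proves (b).

Let $t,t'$ lie in one cell of $\cQ_{i_*}(s)$, and let $\tau=t-t'$. Then $|\gamma_k|\leq1$ at the frequencies $e^{-N}$ and $e^{-N'}$. By \eqref{eq:phase}, the first gives $|\tau|\leq Ce^{(1-H)N}$, and the second places $\tau$ within $Ce^{(1-H)N'}$ of $2\pi e^{N'}\Z$. The cell therefore has at most
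\[
Ce^{(1-H)N'}\bigl(1+e^{(1-H)N-N'}\bigr)\leq Ce^{(1-H-3\sigma_1)N}
\]
elements. As $\chi\leq1$, (c) follows.
\end{proof}

A cloud at a high level moves almost rigidly over a shorter window.

\begin{lem}\label{lem:slide}
Let $2\leq i\leq i_*+2$ and $s'\in J_{i-1}(s)$. If $t$ is padded at $s$ and at $s'$, then
\[
\|Z_i(s')-Z_i(s)\|\leq CN^2\eps,\qquad \rho_i(s)\leq2\rho_i(s').
\]
\end{lem}

\begin{proof}
Let $t'$ lie in the cell of $t$ in $\cQ_i(s)$. Up to translation and an additive constant, $f(\cdot+t)-f(\cdot+t')$ is a difference. Lemma~\ref{lem:crude}(c), with $B=J_i(s)$ and $\ell=\ell_i$, gives $d_{J_{i-1}(s)}(t,t')\leq N^2\eps$. Since $t$ is padded at $s'$, the point $t'$ lies in the cell of $t$ in $\cQ_i(s')$. By symmetry, the two cells coincide. For every $t'$ in this cell, the numbers $Y(s)-f(s+t')$ and $Y(s')-f(s'+t')$ differ by at most $N^2\eps$. Both claims follow, because $\log\chi$ is Lipschitz and $X$ is bounded and Lipschitz.
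\end{proof}

\section{Shearing and decay}\label{sec:shear}

\subsection{Statement and preparation}
Fix $s$ and $1\leq i\leq i_*+1$. We enlarge $J_i(s)$ to $J_{i+2}(s)$ in small steps. To pass from a dyadic interval to its parent, cut its sibling into $K$ equal pieces and add them one at a time, starting with the adjacent piece. This produces intervals
\[
J_i(s)=B_0\subset B_1\subset\dots\subset B_{2wK}=J_{i+2}(s)
\]
and dyadic \emph{steps} $I_n=B_n\setminus B_{n-1}$.

\begin{defi}
Given $(s,t,\zeta)$ and $i$, a time $s'$ is \emph{good} if $t$ is padded at $s'$ and
\[
\|Z_{i-1}(s')-Z_i(s)\|<\eta\|Z_i(s)\|.
\]
Otherwise it is \emph{bad}. A step is a \emph{gate} if bad times fill a proportion at least $\eta$ of it. Let $G_i\leq2wK$ be the number of gates, and put $G_0=0$.
\end{defi}

For $0\leq i\leq i_*+1$, let
\[
V_i=\E\bigl[\rho_i^\beta\|Z_i\|^2\bigr],\qquad D_i=\E\bigl[\rho_i^\beta\|Z_{i+1}-Z_i\|^2\bigr].
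\]
Put $D_{-1}=0$ and $D_i^*=D_{i-1}+D_i+D_{i+1}+D_{i+2}$ for $i<i_*$. We have $\rho_i^\beta\leq\exp(N^{0.01})$, which is smaller than any fixed negative power of $\eps$.

The proof of Theorem~\ref{thm:main} rests on two propositions. The first says that, up to a small total error, a cloud can shrink only at gates. The second says that gates are paid for by increments of the martingale.

\begin{prop}\label{prop:count}
There is an event $\Omega$ of probability at least $1-\eps^{1/4}$ on which
\[
\log(\rho_i/\rho_{i+1})\leq Cw(\log N)\,G_i+u_i\qquad(0\leq i\leq i_*+1).
\]
Here $u_0=Cw^2$, and $u_i=CN^{0.02}\min\{w,N/(iw)\}$ for $i\geq1$.
\end{prop}

\begin{prop}\label{prop:gates}
For $0\leq i<i_*$,
\[
\E\bigl[\rho_{i+3}^\beta\|Z_i\|^2G_i\bigr]\leq CwK\eta^{-3}D_i^*+\eps^{1/4}.
\]
\end{prop}

\subsection{Counting the cells}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Call $t$ \emph{regular} if it is padded at $s$ and $s+t\notin E$. This fails with probability at most $2\eps^{1/3}$.

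Let $i\geq1$. Fix $s$, a cell $Q$ of $\cQ_i(s)$, and a value $y$ of $Y$. Each $t\in Q$ then determines $\zeta=y-f(s+t)$, and hence its gates. The vector $Z_i(s)$ is the same for all $t\in Q$. We claim that, for each integer $g\geq0$, the regular $t\in Q$ with $G_i=g$ meet at most
\begin{equation}\label{eq:cells}
\exp\bigl(Cgw\log N+CN^{0.02}\min\{w,N/(iw)\}\bigr)
\end{equation}
cells of $\cQ_{i+1}(s)$.

\medskip\noindent\textbf{Step 1: Signatures.}
Divide $\R/3\Z$ into $\lceil3N\rceil$ equal arcs. To \emph{record} a real number is to name the arc containing it. Two numbers with the same record that differ by at most $1$ differ by at most $1/N$.

The \emph{signature} of $t$ is the list of its gates, together with the following records for each gate $I_n$:
\begin{itemize}
\item the number $f(s_n+t)-f(s+t)$, where $s_n$ is the midpoint of $I_n$;
\item the real and imaginary parts of $c_ke^{\ii b_kt}$, for all $k$ with $1/\ell_{i+2}\leq b_k<1/\ell_i$.
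\end{itemize}
There are at most $Cw$ such $k$. So there are at most $\exp(Cgw\log N)$ signatures with $g$ gates.

\medskip\noindent\textbf{Step 2: Curves with the same signature stay together.}
Let $t,t'\in Q$ be regular and have the same signature. Put
\[
h(s')=\bigl(f(s'+t)-f(s+t)\bigr)-\bigl(f(s'+t')-f(s+t')\bigr).
\]
This is the difference of the two values of $Y(s')$. As a function of $s'+t'$, it is a difference in the sense of Section~\ref{sec:contact}, and $s+t'\in[0,2L)\setminus E$. Its coefficients $c_ke^{\ii b_kt}-c_ke^{\ii b_kt'}$ have modulus $|\gamma_k|$. Since $t,t'\in Q$, we have $|h|\leq\eta$ on $B_0$, and $|\gamma_k|\leq\eps$ whenever $b_k\geq1/\ell_i$.

We prove by induction on $n$ that $\avg_{I_n}|h|\leq50\eta$. The interval $B_{n-1}$ is a union of at least $K$ dyadic intervals of length $|I_n|$. Each of them is either contained in $B_0$, or is a union of earlier steps and possibly $B_0$. So Lemma~\ref{lem:predict} applies with $B=B_{n-1}$ and $I=I_n$. In particular, $|h|\leq1$ on $I_n$.

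Suppose that $I_n$ is a gate. The records agree, so $|h(s_n)|\leq1/N$ and the coefficients of $h_2$ have modulus at most $2/N$. Lemma~\ref{lem:predict} gives $|h|\leq\eta+Cw/N\leq2\eta$ on $I_n$.

Suppose that $I_n$ is not a gate. Then a proportion at least $1-2\eta$ of the times $s'\in I_n$ are good for both $t$ and $t'$. Fix such a time. We have $J_{i-1}(s')\subset I_n$ and $\avg_{B_n}|h|\leq1$. Lemma~\ref{lem:crude}(c), with $\ell=\ell_i$, gives $d_{J_{i-1}(s')}(t,t')\leq N^2\eps$. Since $t$ is padded at $s'$, the points $t$ and $t'$ lie in the same cell $Q'$ of $\cQ_{i-1}(s')$.

The two vectors $Z_{i-1}(s')$ are therefore values of the same function $z_{Q',s'}$, at points that differ by $h(s')$. Both are at distance less than $\eta\|Z_i(s)\|$ from $Z_i(s)$. By Lemma~\ref{lem:rotate},
\[
\tfrac1{10}|h(s')|\cdot\tfrac12\|Z_i(s)\|<2\eta\|Z_i(s)\|.
\]
Hence $|h(s')|\leq40\eta$, and $\avg_{I_n}|h|\leq42\eta$. This completes the induction. In particular,
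\begin{equation}\label{eq:together}
\avg_{J_{i+2}(s)}|h|\leq1.
\end{equation}

\medskip\noindent\textbf{Step 3: Refining the phases.}
Let $\Sigma=\{k:N^2/\ell_{i+2}<b_k<1/\ell_i\}$. This set contains $\cK_{i+1}$ and has at most $Cw$ elements. Fix a regular $t_0\in Q$, and let $t$ range over the regular points of $Q$ with the same signature. By \eqref{eq:together}, Lemma~\ref{lem:crude}(a) and \eqref{eq:phase}, the vectors
\[
\bigl(|c_k|\,\langle b_k(t-t_0)\rangle\bigr)_{k\in\Sigma}
\]
have sup norm at most $2\pi$. Since $|c_k|\geq\ell_i^H/\Lambda$ on $\Sigma$, Lemma~\ref{lem:rank} applies with $U=ciw$. So these vectors lie in a subspace of dimension $d\leq C\min\{w,N/(iw)\}$. By a volume argument in that subspace, they can be split into at most $(C/\eps^2)^d$ groups of diameter at most $\eps^2$ in the sup norm.

If $t,t'$ lie in one group, then $|\gamma_k|\leq\eps^2$ for $k\in\Sigma$. Thus $d_{i+1}(t,t')\leq\eps^2$. By \eqref{eq:together} and Lemma~\ref{lem:crude}(c) with $\ell=\ell_{i+2}$, also $d_{J_{i+1}(s)}(t,t')\leq N^2\eps$. As $t$ is padded at $s$, the group lies in a single cell of $\cQ_{i+1}(s)$. This proves the bound \eqref{eq:cells}.

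\medskip\noindent\textbf{Step 4: The first level, and the conclusion.}
There are at most $Cw$ indices with $b_k\geq\ell_1^{-2/(1-H)}$, and they satisfy $|c_k|\leq e^{Cw}$. Sort the points $t$ into at most $e^{Cw^2}$ groups, in each of which all the corresponding numbers $c_ke^{\ii b_kt}$ vary by at most $\eps^2$. The sum of the other terms of $f$ has derivative $O(\ell_1^{-2})$. So each group has diameter at most $\eps^2$ for $d_1$, and at most $N^2\eps$ for $d_{J_1(s)}$. The regular points therefore meet at most $e^{Cw^2}$ cells of $\cQ_1(s)$.

Among any $n$ cells, those of conditional probability less than $\eps/n$ have total conditional probability at most $\eps$. Apply this for each $i$ and each $g\leq2wK$, and recall that the conditional probability of the cell of $t$ is $\rho_{i+1}/\rho_i$. Since $\log(1/\eps)=N^{0.02}$ can be absorbed in $u_i$, the stated inequalities hold outside an event of probability at most $2\eps^{1/3}+N^2\eps$.
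\end{proof}

\subsection{The expected number of gates}

\begin{proof}[Proof of Proposition~\ref{prop:gates}]
We may assume that $i\geq1$. Put
\[
\Xi(s)=\rho_{i+3}(s)^\beta\sum_{l=i-1}^{i+2}\|Z_{l+1}(s)-Z_l(s)\|^2
+\exp(N^{0.01})\,\mathbf 1_{\{t\text{ is not padded at }s\}}+\eps.
\]
Since $(\rho_l)$ is non-increasing, $\E\,\Xi\leq D_i^*+\eps^{0.3}$. We claim that every bad time $s'\in J_{i+2}(s)$ satisfies
\begin{equation}\label{eq:bad}
\eta^2\rho_{i+3}(s)^\beta\|Z_i(s)\|^2\leq C\bigl(\Xi(s)+\Xi(s')\bigr).
\end{equation}
This is clear if $t$ fails to be padded at $s$ or at $s'$. Otherwise, Lemma~\ref{lem:slide} at level $i+3$ gives $\rho_{i+3}(s)\leq2\rho_{i+3}(s')$ and
\begin{align*}
\eta\|Z_i(s)\|&\leq\|Z_{i-1}(s')-Z_i(s)\|\\
&\leq\|Z_{i-1}(s')-Z_{i+3}(s')\|+CN^2\eps+\|Z_{i+3}(s)-Z_i(s)\|.
\end{align*}
Squaring proves \eqref{eq:bad}. By the definition of a gate,
\[
\rho_{i+3}^\beta\|Z_i\|^2G_i\leq C\eta^{-3}\sum_{n=1}^{2wK}\bigl(\Xi(s)+\avg_{I_n}\Xi\bigr).
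\]
Fix $t$ and $\zeta$. The $K$ steps that fill one sibling contribute $K$ times the mean of $\Xi$ on that sibling. As $s$ is uniform in $[0,L)$, the sibling is uniform among the dyadic subintervals of its length. The expectation of the sum is therefore $4wK\,\E\,\Xi$, and the proposition follows.
\end{proof}

\subsection{Decay of the martingale}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $0\leq i<i_*$. Martingale increments are orthogonal, and $\rho_i$ is determined by the data at level $i$. Hence
\begin{equation}\label{eq:energy}
V_i+D_i-V_{i+1}=\E\bigl[(\rho_i^\beta-\rho_{i+1}^\beta)\|Z_{i+1}\|^2\bigr].
\end{equation}
The complement of $\Omega$ contributes at most $\eps^{1/5}$ to the right side. On $\Omega$, we use
\[
\rho_i^\beta-\rho_{i+1}^\beta\leq\beta\rho_i^\beta\log(\rho_i/\rho_{i+1}),\qquad
\|Z_{i+1}\|^2\leq2\|Z_i\|^2+2\|Z_{i+1}-Z_i\|^2.
\]
Since $G_l\leq2wK$, Proposition~\ref{prop:count} gives $\beta\log(\rho_l/\rho_{l+1})\leq1/100$ on $\Omega$ for all $l\leq i_*+1$. In particular $\rho_i^\beta\leq2\rho_{i+3}^\beta$ there. So the right side of \eqref{eq:energy} is at most
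\[
\tfrac1{50}D_i+2\beta u_iV_i+C\beta w(\log N)\,\E\bigl[\rho_{i+3}^\beta\|Z_i\|^2G_i\bigr]+\eps^{1/5}.
\]
Our parameters satisfy $\beta w^2K\eta^{-3}\log N\leq CN^{-0.01}\log N$, which tends to $0$. Proposition~\ref{prop:gates} therefore yields
\begin{equation}\label{eq:recursion}
(1-2\beta u_i)V_i+D_i\leq V_{i+1}+\tfrac1{20}D_i^*+2\eps^{1/5}.
\end{equation}

Let $\pi_i=\prod_{i\leq l<i_*}(1-2\beta u_l)$, an empty product being $1$. We have $\beta u_l\leq1/100$ and $\beta\sum_lu_l\leq C\log N$. Hence $\pi_i\leq\pi_{i+1}\leq2\pi_i$ and $\pi_0\geq N^{-C}$.

Multiply \eqref{eq:recursion} by $\pi_{i+1}$ and sum over $0\leq i<i_*$. The terms in $V$ telescope. For $l<i_*$, the coefficient of $D_l$ is $\pi_{l+1}$ on the left and at most $\frac4{20}\pi_{l+2}\leq\pi_{l+1}$ on the right. We obtain
\[
\pi_0V_0\leq V_{i_*}+D_{i_*}+D_{i_*+1}+1\leq Ce^{\beta(1-H-2\sigma_1)N},
\]
where the last step uses Lemma~\ref{lem:ends}(c). By Lemma~\ref{lem:ends}(b),
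\[
\E\|Z_0\|^2\leq e^{-\beta(1-H-\sigma_1)N}V_0+C\eps\leq N^C\exp(-\sigma_1N^{0.01}).
\]
Lemma~\ref{lem:ends}(a) completes the proof.
\end{proof}

\section{Proofs of the results on local times and Weierstrass-type functions}\label{sec:proofs}

In this section $f$ is the full series \eqref{eq:series}, and constants may depend on $f$, $g$ and $I$. Write $\psi_\delta=\delta^{-1}\psi(\cdot/\delta)$. For a probability measure $\mu$ and any integer $n_0$,
\begin{equation}\label{eq:LP}
\mu=\varphi_{2^{-n_0}}*\mu+\sum_{n>n_0}\psi_{2^{-n}}*\mu
\end{equation}
in the sense of distributions. So $\mu$ is absolutely continuous if the series converges in $L^1$. For $r=\delta^{1/H}$, the series $f_r=\delta^{-1}f(r\,\cdot)$ belongs to $\cL$, has frequencies $rb_k$, and satisfies
\begin{equation}\label{eq:scale}
\|\psi_\delta*\mu_{f,I}\|_{L^1}=\|\psi*\mu_{f_r,r^{-1}I}\|_{L^1}.
\end{equation}

\subsection{Existence of local times}

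\begin{proof}[Proof of Theorem~\ref{thm:A}]
Choose $\Gamma\geq2$ with $\log b_{k+1}\leq\Gamma\log b_k$ for large $k$. Let $\delta=2^{-n}$, $r=\delta^{1/H}$ and $N_0=\log(1/r)$. For large $n$, there are $k,k'$ with
\[
\log b_k\in[\Gamma^{-4}N_0,\Gamma^{-3}N_0],\qquad \log b_{k'}\in[\Gamma^{-2}N_0,\Gamma^{-1}N_0].
\]
Theorem~\ref{thm:main} applies to $f_r$ and $r^{-1}I$, with $N=N_0-\log b_k$, $N'=N_0-\log b_{k'}$ and $\sigma=\Gamma^{-5}$. By \eqref{eq:scale}, $\|\psi_{2^{-n}}*\mu_{f,I}\|_{L^1}\leq C\exp(-cn^{1/100})$, which is summable.
\end{proof}

\subsection{Level sets and graphs}
Let $F=f+g$, where $g$ is $H'$-H\"older on the compact interval $I$ and $H<H'\leq1$.

\begin{lem}\label{lem:uniform}
Let $J\subset I$ be an interval with $|J|\leq1$, let $0<\delta\leq|J|^H$, and put $N_0=\log(|J|\delta^{-1/H})$. Then
\[
\|\psi_\delta*\mu_{F,J}\|_{L^1}\leq C\exp(-cN_0^{1/100})
\]
in each of the following cases, with constants independent of $J$ and $\delta$:
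\begin{enumerate}
\item[(i)] $\log b_{k+1}/\log b_k\to1$, and $N_0\geq\kappa\log(1/\delta)$ for a fixed $\kappa>0$;
\item[(ii)] $\sup_kb_{k+1}/b_k<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $N_0$ is large. Let $r=\delta^{1/H}\leq e^{-N_0}$. In both cases, every point of $[-N_0/2,0]$ is within $o(N_0)$ of some $\log(rb_k)$. So $f_r$ has frequencies $e^{-N}$ and $e^{-N'}$ with
\[
N=\tfrac14(H'-H+o(1))N_0,\qquad N'=(\tfrac12+o(1))N.
\]
Divide $r^{-1}J$ into intervals with lengths between $e^{2N}$ and $2e^{2N}$. On each of them, $\delta^{-1}g(r\,\cdot)$ oscillates by at most $Ce^{2N}r^{H'-H}\leq Ce^{-N}$. Replacing this function by a constant changes the $L^1$ norm in Theorem~\ref{thm:main} by at most $Ce^{-N}$. Apply that theorem with $\sigma=1/4$ on each interval, and average.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Lemma~\ref{lem:uniform}(i) and \eqref{eq:LP}, each $\mu_{F,J}$ has a density $p_J$. Divide $I$ into $2^m$ equal intervals, and let $J^m(x)$ be the one containing $x$. Fix $\kappa>0$ and put $n_0=\lceil(H+\kappa)m\rceil$. For such an interval $J$, with $m$ large, and for $\delta=2^{-n}$ with $n>n_0$, we have $N_0\geq cn$. Here $c$ depends on $\kappa$. Lemma~\ref{lem:uniform}(i) and \eqref{eq:LP} give
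\[
p_J\leq\|\varphi\|_\infty2^{n_0}+|R_J|,\qquad \|R_J\|_{L^1}\leq C\exp(-cm^{1/100}).
\]
On the set where $p_J>\|\varphi\|_\infty2^{n_0+1}$ we have $p_J\leq2|R_J|$. So this set has $\mu_{F,J}$-measure at most $2\|R_J\|_{L^1}$. By the Borel--Cantelli lemma, almost every $x\in I$ satisfies
\begin{equation}\label{eq:BC}
p_{J^m(x)}(F(x))\leq C2^{(H+\kappa)m}\qquad\text{for all large }m.
\end{equation}

Disintegrate normalized Lebesgue measure on $I$ into probability measures $\nu_y$ on the level sets $I\cap F^{-1}(y)$. For $\mu_{F,I}$-almost every $y$, and all the intervals $J$ above,
\[
\nu_y(J)=\frac{|J|\,p_J(y)}{|I|\,p_I(y)}.
\]
By \eqref{eq:BC}, for $\mu_{F,I}$-almost every $y$ and $\nu_y$-almost every $x$, we have $\nu_y(J^m(x))=O(2^{-(1-H-\kappa)m})$. Apply Billingsley's lemma \cite[Ch.~1]{BP} and let $\kappa\to0$. This gives
\[
\dim_{\mathrm H}(I\cap F^{-1}(y))\geq1-H\qquad\text{for $\mu_{F,I}$-almost every }y.
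\]
Since $\mu_{F,I}$ is absolutely continuous, these $y$ form a set of positive Lebesgue measure.

Let $d\geq1$ be the Hausdorff dimension of the graph. By Marstrand's slicing theorem \cite[Thm.~1.6.1]{BP}, Lebesgue almost every level set has dimension at most $d-1$. Hence $d\geq2-H$. As $F$ is $H$-H\"older on $I$, the upper box dimension of the graph is at most $2-H$. So both dimensions of the graph equal $2-H$, and the slicing theorem gives the matching upper bound for the level sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $J\subset I$ with $|J|\leq1$. Choose $n_0$ in \eqref{eq:LP} so that $2^{n_0}$ is comparable to a large constant multiple of $|J|^{-H}$. By Lemma~\ref{lem:uniform}(ii), $p_J$ is the sum of a function bounded by $C|J|^{-H}$ and a function of $L^1$ norm at most $1/2$. Since $\int p_J=1$, the set $\{p_J>0\}$ has Lebesgue measure at least $c|J|^H$.

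Up to a null set, $\{p_J>0\}$ is contained in $\{p_I>0\}$ and lies within distance $C|J|^H$ of $F(x)$, for any $x\in J$. Letting $J$ shrink to $x$, we see that no point of $F(I)$ is a Lebesgue density point of $\{p_I=0\}$. Hence $p_I>0$ almost everywhere on $F(I)$.
\end{proof}

\subsection{Weierstrass-type functions}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
The first function is a series \eqref{eq:series} with constant frequency ratio. For the second, write $\phi(x)=\alpha_0+\sum_{m=1}^M\re(\alpha_me^{2\pi\ii mx})$. Declare two elements of $\{1,\dots,M\}$ equivalent if their ratio is an integer power of $b$, and choose a representative $m_0$ of each class. For large $n$, the coefficient of $W^\phi_{\lambda,b}$ at the frequency $2\pi m_0b^n$ is $\lambda^nA(m_0)$, where
\[
A(m_0)=\sum_{l\in\Z:\ m_0b^l\in\{1,\dots,M\}}\lambda^{-l}\alpha_{m_0b^l}.
\]
If every $A(m_0)$ vanishes, then $W^\phi_{\lambda,b}$ is a finite trigonometric sum. Otherwise, apart from finitely many terms, its frequencies form a finite union of disjoint geometric progressions of ratio $b$. Consecutive frequencies then have finitely many possible ratios, all larger than $1$, and each amplitude is comparable to its frequency raised to the power $-H$. So $W^\phi_{\lambda,b}$ is a series \eqref{eq:series} with bounded ratios plus a smooth drift, and Theorems~\ref{thm:B} and~\ref{thm:C} apply.
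\end{proof}

\end{document}
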